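# Finding Hamilton cycles in semirandom graphs and in expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semirandom graph is obtained from a random graph by letting an adversary add edges. The new edges destroy no Hamilton cycle, but they may mislead an algorithm which looks for one. We give a deterministic polynomial time algorithm which finds a Hamilton cycle in every large graph in which small sets expand by a factor of two and any two large disjoint sets are joined by an edge. With high probability, it succeeds on all supergraphs of the random graph process stopped when the minimum degree reaches two. This is the best possible answer to a question of Feige. The algorithm also finds a Hamilton cycle in every $C$-expander, for a large constant $C$. For such expanders a polynomial time algorithm was previously known under an additional spectral assumption.

## 1 Introduction

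Semirandom models, studied by Blum and Spencer (1995) and by Feige and Kilian (2001), test whether an algorithm for random inputs survives changes which should only make its task easier. In the model for Hamiltonicity we first draw the binomial random graph $G(n,p)$. An adversary inspects it and adds any edges he likes. The algorithm sees only the resulting graph and has to find a Hamilton cycle in it. Feige (2020) asked how small $p$ may be if this is to be done in polynomial time.

Without the adversary the problem is well understood. The random graph process becomes Hamiltonian when its minimum degree reaches two (Bollobás (1984)), and at that moment algorithm HAM of Bollobás, Fenner and Frieze (1987) finds a Hamilton cycle. The analysis of HAM relies on the input being random. With the adversary, the problem is easy if $p$ exceeds a large multiple of $\sqrt{\ln n/n}$. In that range the connectivity is larger than the independence number, and the proof of Chvátal and Erdős (1972) is constructive. A modification of HAM for semirandom inputs was proposed by Keydar (2002), whose thesis we know only through Nivasch (2003). As far as we know, no polynomial time algorithm has been shown to work at the threshold.

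It is natural to look for conditions which are preserved when edges are added. Hefetz, Krivelevich and Szabó (2009) gave such a condition for the existence of a Hamilton cycle. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov (2024) proved that a large constant vertex expansion suffices. Their proof makes choices which refer to all small sets of vertices, and they obtain a polynomial time algorithm for regular graphs with a large spectral ratio. The recent theorems of Bradač and Janzer (2026) and Müyesser (2026) also concern regular graphs. The adversary can destroy both regularity and the spectral ratio. Our aim is an algorithm which needs vertex expansion only.

Limits are taken as $n\to\infty$, and an event holds *with high probability* if its probability tends to one. Inequalities are claimed for sufficiently large $n$. For a set $X$ of vertices of the input graph, $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$.

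## 2 Main results

Let $G$ be a graph on a set $V$ of $n$ vertices, and put
$$m=\lceil 10^{-4}n\rceil,\qquad t=\lceil\log_2 n\rceil .$$
We consider two properties, both of which are preserved when edges are added.

- **P1** $|N(X)|\ge 2|X|$ for every $X\subseteq V$ with $|X|<m$.
- **P2** Any two disjoint sets of at least $m$ vertices are joined by an edge.

Our algorithm does not look for badly expanding sets in advance. It runs until a search for rotations gets stuck, and the failed search exhibits such a set. This set is then covered by paths which are never broken in the next attempt. Here is an outline; the terms are defined in the following sections.

> **Algorithm RHAM.** Split $V$ into halves $U$ and $W$. Let $B=Z=\emptyset$ and let $F_0$ have no edges.
> 1. Build a *frame* $H$ in $W\setminus Z$.
> 2. Extend $F_0\cup H$ to a 2-factor with $O(t^2)$ cycles.
> 3. Change it into a 2-factor *anchored* in $H$. Use $H$ to merge its cycles, and stop.
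> 4. If Step 2 or 3 is interrupted by an *obstacle* $S$, add $S$ to $B$. Change the linear forest $F_0$ so that all vertices of $B$ have degree two in it, enlarge the reserved set $Z$, and return to Step 1.

Our main result is deterministic.

**Theorem 1.** *There is $n_0$ such that RHAM finds a Hamilton cycle, in time $O(n^9)$, in every graph on $n\ge n_0$ vertices with properties **P1** and **P2**.*

Add the edges of the complete graph on $V$ in a uniformly random order, and let $G_\tau$ be the first graph in this process with minimum degree two.

**Theorem 2.** *With high probability RHAM finds a Hamilton cycle in every graph on $V$ which contains $G_\tau$. In particular, if $p=(\ln n+\ln\ln n+c_n)/n$, then*
$$\lim_{n\to\infty}\Pr\{\text{RHAM succeeds on all supergraphs of }G(n,p)\}=\begin{cases}0&\text{for }c_n\to-\infty;\\ e^{-e^{-c}}&\text{for }c_n\to c;\\ 1&\text{for }c_n\to\infty.\end{cases}$$

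**Remark 1.** No algorithm can succeed earlier in the process, as the adversary may add nothing.

Following Draganić et al. (2024), a graph on $n\ge3$ vertices is a *$C$-expander* if $|N(X)|\ge C|X|$ whenever $|X|<n/(2C)$, and any two disjoint sets of at least $n/(2C)$ vertices are joined by an edge.

**Theorem 3.** *For every sufficiently large constant $C$, a Hamilton cycle in a $C$-expander can be found deterministically in time $O(n^9)$.*

*Proof.* Let $C\ge\max\{5000,n_0\}$. If $n<n_0$, the graph is complete. Otherwise **P2** holds, since $n/(2C)\le m$. If $n/(2C)\le|X|<m$, then $|N(X)|\ge n-|X|-n/(2C)\ge2|X|$. Thus **P1** holds too, and Theorem 1 applies. ∎

**Remark 2.** Our proof does not use the theorem of Draganić et al. (2024), but it owes several ideas to their work. These are rotating many paths at once, using four sets to make the rotations at two ends independent, and finishing with a structure set aside in advance. Covering troublesome vertices by paths goes back at least to Broder, Frieze and Shamir (1994). We have not tried to optimise the exponent $9$ or the constant $10^{-4}$.

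Section 3 introduces rotations, and Section 4 collects the consequences of **P1** and **P2**. Frames are constructed in Section 5. In Section 6 we show how to gain an edge while controlling the new cycles. The correctness of RHAM is proved in Section 7 and its running time is bounded in Appendix A. Theorem 2 is proved in Appendix B.

## 3 Notation and basic facts

A spanning subgraph $F$ of $G$ is *thin* if its maximum degree is at most two. Its components are cycles and $n-|E(F)|$ paths, where an isolated vertex counts as a path. A *linear forest* is a thin graph without cycles, and a *2-factor* is a thin graph without paths. We write $N_F[X]$ for the set $X$ together with all its neighbours in $F$. If $F$ is thin, then $|N_F[X]|\le3|X|$.

We use a version of the rotations of Pósa (1976). A *state* is a pair $(F,z)$, where $F$ is thin and $\deg_F(z)\le1$. We call $z$ its *tip*. A sequence of rotations starts in a state whose tip $x$ is called the *origin*.

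Let $(F,z)$ be the current state. Let $u$ be a vertex which is not isolated in $F$ and satisfies $zu\in E(G)\setminus E(F)$. Choose a neighbour $u'$ of $u$ in $F$ as follows.

- If $u$ lies on the path of $F$ ending at $z$, then $u'$ is the neighbour closer to $z$.
- Otherwise $u'$ is a neighbour farthest from $x$ in $F$. Distances may be infinite, and ties are broken by a fixed order of $V$.

The *rotation with pivot $u$* leads to the state $(F+zu-uu',u')$. The vertices $z$ and $u$ lie in different components of $F-uu'$. Hence **a rotation creates no new cycle**. It preserves the number of edges, and the edge it deletes is incident to the pivot. If a sequence of rotations leads from $(F,x)$ to $(F',z)$, then
$$\deg_{F'}+\mathbf 1_z=\deg_F+\mathbf 1_x,\tag{1}$$
where $\mathbf 1_v$ is the indicator function of $v$.

A sequence *touches* its pivots and its tips, including the origin. An untouched vertex keeps its incident edges.

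**Lemma 1.** *Apply to $F$ one or more sequences of rotations, one after another. Let $T$ be the set of all their tips and $A$ the set of all their pivots. Then*

(i) *every touched vertex lies in $N_F[T]$;*

(ii) *every touched vertex which is not an origin lies in $N_F[A]$.*

*Proof.* Just before a vertex is first touched, it has the same edges as in $F$. If it is first touched as a pivot, the new tip is therefore its neighbour in $F$. If it is first touched as a new tip, the pivot is its neighbour in $F$. ∎

Procedure $\mathrm{SEARCH}(F,x,A)$ explores rotations with pivots in $A$ in breadth-first order, as HAM does. It starts by storing $(F_x,x)=(F,x)$ and setting $S_0=\{x\}$. For $i=0,\dots,t-1$ it tries all rotations with pivots in $A$ from the stored states $(F_z,z)$, $z\in S_i$. A resulting state is stored if its tip has not been seen before, and $S_{i+1}$ is the set of all tips seen so far. We call the search *wide* if $|S_t|\ge2m$.

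A vertex $u\ne x$ which is isolated in $F$ is never touched. If such a vertex is adjacent in $G$ to a stored tip $z$, we call $F_z+zu$ an *extension*. It is thin, has one edge more than $F$, and has no new cycle.

**Lemma 2.** *In $\mathrm{SEARCH}(F,x,A)$ the following hold.*

(i) *If $i<t$, and $u\in A$ is not isolated in $F$ and is adjacent in $G$ to a vertex of $S_i$, then $u\in N_F[S_{i+1}]$.*

(ii) *If the search is not wide and has no extension, then $|N(S_i)\cap A|\le6|S_i|$ for some $i<t$.*

*Proof.* (i) Let $z\in S_i$ be adjacent to $u$. We may assume that $u\notin N_F[S_i]$. All tips of the sequence leading to $(F_z,z)$ lie in $S_i$. By Lemma 1(i) this sequence does not touch $u$. Thus the rotation of $(F_z,z)$ with pivot $u$ is possible, and it puts into $S_{i+1}$ a neighbour of $u$ in $F$.

(ii) Since $2^t\ge 2m$, there is $i<t$ with $|S_{i+1}|<2|S_i|$. No vertex of $N(S_i)$ is isolated in $F$, so (i) gives $|N(S_i)\cap A|\le3|S_{i+1}|\le6|S_i|$. ∎

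## 4 Graph properties

From now until the end of Section 7, $G$ has properties **P1** and **P2**. Property **P1** is used only in the following lemma.

**Lemma 3.** *Let $B$ and $S$ be disjoint sets with $|B\cup S|<m$. Let $F$ be a linear forest in which all vertices of $B$ have degree two. We can find a linear forest $F'$ in which all vertices of $B\cup S$ have degree two, such that at most $2|S|$ vertices outside $S$ are isolated in $F$ but not in $F'$.*

*Proof.* Take $x\in S$ of degree at most one. Run $\mathrm{SEARCH}(F,x,V)$ without the depth limit, until no new tip appears. Let $T$ be the final set of tips.

If some $z\in T$ lies outside $B\cup S$, replace $F$ by $F_z$. Otherwise, if there is an extension, replace $F$ by it. By (1), either change raises the degree of $x$ and lowers no degree in $B\cup S$. Apart from $x$, at most one vertex ceases to be isolated.

One of these changes is always possible. Indeed, otherwise $|T|<m$, and the proof of Lemma 2(i) shows that $N(T)\subseteq N_F[T]$. Therefore
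$$|N(T)|\le\sum_{z\in T}\deg_F(z)\le2|T|-1,$$
contrary to **P1**. At most $2|S|$ changes give $F'$. ∎

The next lemma shows that a search with many pivots is wide for most origins. The set $D$ is obtained by the cleaning argument used by Draganić et al. (2024). It appears only in the analysis and is never computed.

**Lemma 4.** *Let $F$ be thin, and let $A_1,A_2$ be sets of at least $n/100$ vertices of degree two in $F$. There is a set $D$ with $|D|<2m$ and the following property. Let $i\in\{1,2\}$ and let $(F^*,x)$ be a state with $x\notin D$. If all but at most six vertices of $A_i\setminus N_F[D]$ have the same edges in $F^*$ as in $F$, then $\mathrm{SEARCH}(F^*,x,A_i)$ is wide.*

*Proof.* We first find $D$ such that
$$|N(X)\cap(A_i\setminus N_F[D])|\ge12|X|\quad\text{for }i=1,2\text{ and all }X\subseteq V\setminus D\text{ with }|X|<2m.\tag{2}$$
Start with $D_1=D_2=\emptyset$ and write $D=D_1\cup D_2$. As long as some $X$ and $i$ violate (2), add $X$ to $D_i$. Throughout this process
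$$|N(D_i)\cap(A_i\setminus N_F[D])|\le12|D_i|.$$
Suppose that some $|D_i|$ reaches $m$, and consider the first such moment. Then $|D_i|<3m$ and $|D|<4m$. Hence at least $n/100-12m-36m\ge m$ vertices of $A_i$ lie outside $D_i\cup N(D_i)$, contrary to **P2**. So the process ends with $|D|<2m$ and (2).

Now consider the search and put $X_j=S_j\setminus D$. This set contains $x$. Suppose that $j<t$ and $|X_j|<2m$. By (2), at least $12|X_j|-6\ge6|X_j|$ vertices $u\in A_i\setminus N_F[D]$ lie in $N(X_j)$ and have the same edges in $F^*$ as in $F$. By Lemma 2(i), each such $u$ lies in $N_{F^*}[S_{j+1}]$. Neither $u$ nor its neighbours in $F^*$ belong to $D$, so $u\in N_{F^*}[X_{j+1}]$. Thus $3|X_{j+1}|\ge6|X_j|$. It follows that $|X_t|\ge\min\{2m,2^t\}=2m$. ∎

The following facts are standard. The first is the depth-first search argument of Ben-Eliezer, Krivelevich and Sudakov (2012).

**Lemma 5.** *If $|Y|\ge n/10$, then we can find in $G[Y]$*

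(i) *a path with at least $|Y|-2m$ vertices;*

(ii) *an even cycle with at most $3t$ vertices.*

*Proof.* (i) Run depth-first search in $G[Y]$ until there are equally many finished and unvisited vertices. No edge joins these two sets, so each has fewer than $m$ elements. The remaining vertices are on the stack and form a path.

(ii) By **P2**, independent sets have fewer than $2m$ vertices. Turán's theorem then gives at least $6|Y|$ edges in $G[Y]$. Choose greedily a bipartite subgraph with at least $3|Y|$ edges. Repeatedly deleting vertices of degree at most two leaves a non-empty graph of minimum degree at least three. Breadth-first search finds in it a cycle with at most $2t+1$ vertices, and this cycle is even. ∎

Finally we need to join prescribed pairs of vertices by disjoint paths. We build a small complete minor in the manner of Plotkin, Rao and Smith (1994), and route the paths through it as in Robertson and Seymour (1995). If the routing fails, we discard some vertices and ask for new pairs. Put $k=8t^5$.

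**Lemma 6.** *Let $Y$ and $W_0$ be disjoint sets with $|W_0|\ge n/5$. Suppose that a rule assigns to every $Y'\subseteq Y$ with $|Y\setminus Y'|<m$ a set $X\subseteq Y'$ of at most $k$ vertices, divided into pairs. Using the rule $O(nk)$ times, we can find one such $Y'$ together with vertex-disjoint paths joining its pairs. Each path has inner vertices, and they all lie in $W_0$.*

*Proof.* We maintain a set $R\subseteq W_0$ of unused vertices, a set $D\subseteq Y\cup W_0$ of discarded vertices, and at most $2k$ *branch sets* in $W_0$. All these sets are disjoint, and they satisfy the following conditions.

- Each branch set is connected and has at most $6kt$ vertices. Any two branch sets are joined by an edge.
- No edge joins $D$ and $R$.
- At most $|D|$ vertices of $W_0$ lie outside $R$, $D$ and the branch sets.
- $|D|<m$.

Initially $R=W_0$, $D=\emptyset$, and there are no branch sets. Note that the branch sets always have at most $12k^2t\le m$ vertices in total.

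Call a non-empty set $S$ *disposable* if it consists of whole branch sets and of vertices from $R\cup(Y\setminus D)$, and
$$|S|<2m,\qquad |N(S)\cap R|\le|S|.$$
To discard $S$, we add it to $D$, remove $S\cup N(S)$ from $R$, and forget the branch sets inside $S$. This preserves the first three conditions. Afterwards $|D|<3m$, so $|R|\ge n/5-7m\ge m$. Now **P2** restores the fourth condition. We repeat the following step.

*Case 1: there are fewer than $2k$ branch sets.* Take $v\in R$. For $K=\{v\}$ and for every branch set $K$, put
$$K^0=K,\qquad K^{j+1}=K^j\cup(N(K^j)\cap R).$$
If one of the sets $K^j$, $j<t$, is disposable, discard it.

Otherwise these sets double in size until they have at least $2m$ vertices. Hence $|K^t\cap R|\ge m$ for every $K$. By **P2**, the sets $\{v\}^t$ and $K^t\cap R$ intersect or are joined by an edge. So for every branch set $K$ there is a path in $G[R]$, with at most $2t+1$ vertices, from $v$ to a neighbour of $K$. We remove $v$ and these paths from $R$ and make them a new branch set.

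*Case 2: there are $2k$ branch sets.* Apply the rule to $Y'=Y\setminus D$ and obtain $X$. In the graph induced by $X$, $R$ and the branch sets, contract each branch set to a vertex. Apply Menger's theorem to $X$ and the set of contracted vertices.

Suppose that it gives $|X|$ disjoint paths. Stop each at its first contracted vertex. The two members of a pair then reach two branch sets of their own. These sets are connected and adjacent, so we can join the pair through them. This finishes the construction.

Otherwise we obtain a separating set $\Sigma$ with $|\Sigma|<|X|$. Delete $\Sigma$. Let $S'$ be the union of the components which meet $X$, and let $S''$ be the union of the components which contain contracted vertices. Undo the contractions. The sets $S'$ and $S''$ are disjoint and no edge joins them, so one of them has fewer than $m$ vertices. Moreover
$$|N(S')\cap R|\le|\Sigma\setminus X|<|X\setminus\Sigma|\le|S'|,\qquad |N(S'')\cap R|\le|\Sigma|<k\le|S''|.$$
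Thus one of the two sets is disposable, and we discard it.

Each step which does not finish the construction enlarges $D$ or adds a branch set. Hence there are $O(nk)$ steps. ∎

## 5 Frames

Put $s=t^4$ and $\ell=\lfloor n/(10s)\rfloor$. A *frame* is a cycle $H$ in $G$ containing disjoint paths
$$R_1,\ L_1,\ R_2,\quad R_3,\ L_2,\ R_4,\quad\dots,\quad R_{2s-1},\ L_s,\ R_{2s}\tag{3}$$
in this cyclic order, where each $L_i$ has $\ell$ vertices and each $R_j$ has at least two. A 2-factor is *anchored* in $H$ if it contains all the paths $R_j$ and each of its cycles contains at least one of them.

The switches in the next proof are comparators of the kind introduced for linking by Hyde, Morrison, Müyesser and Pavez-Signé (2023). A closely related arrangement, also built from cycles, is the Hamilton router of Müyesser (2026).

**Lemma 7.** *In any set of at least $0.49n$ vertices we can find a frame $H$ such that every 2-factor of $G$ anchored in $H$ can be turned into a Hamilton cycle in time $O(n^2)$.*

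*Proof.* A *switch* consists of an even cycle
$$c,\ a_1,\dots,a_r,\ c',\ b_r,\dots,b_1\qquad(r\ge1)$$
and of disjoint paths joining $a_i$ to $b_i$ for $2\le i\le r$, whose inner vertices lie off the cycle. We call these paths *rungs*.

Let $M$ and $M'$ be the two alternating perfect matchings of the cycle, with $ca_1\in M$ and $cb_1\in M'$. The rungs and $M$ form two paths which cover the switch. One is the edge $T=ca_1$. The other, $T'$, runs from $b_1$ to $c'$ through $b_2,a_2,a_3,b_3,\dots$. Symmetrically, the rungs and $M'$ form the edge $cb_1$ and a path from $a_1$ to $c'$ with the same inner vertices as $T'$.

Consequently, if $T$ and $T'$ are subpaths of different cycles of a 2-factor, then replacing $M$ by $M'$ merges these two cycles. We call this *flipping* the switch.

Split the given set into $Y$ and $W_0$, each with at least $0.24n$ vertices. We describe the rule for Lemma 6. Given $Y'$, use Lemma 5 to find in it $2s$ even cycles with at most $3t$ vertices each, and then paths $L_1,\dots,L_s$ with $\ell$ vertices each, all disjoint. Let $X$ consist of all vertices of the cycles and the ends of the paths. Then $|X|\le6st+2s\le k$.

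Label each cycle as above. This determines the ends of the future paths $T_j,T'_j$ of the $j$th switch, where indices are taken modulo $2s$. The pairs of $X$ are the ends of the following connections:

- the rungs of all switches;
- for each $j$, a path joining an end of $T'_{j-1}$ to an end of $T_j$, which together with $T'_{j-1}$ and $T_j$ will form $R_j$;
- paths joining cyclically consecutive members of the list (3).

Each vertex of $X$ belongs to exactly one pair. Lemma 6 provides all these connections for some $Y'$, and so it provides a frame $H$.

Take an anchored 2-factor. For $j=1,\dots,2s$, flip the $j$th switch if $T_j$ and $T'_j$ lie on different cycles. A flip leaves the paths of the other switches in place, and vertices on a common cycle remain on a common cycle. Since $T_j\subseteq R_j$ and $T'_j\subseteq R_{j+1}$, the vertices of all the paths $R_j$ end up on one cycle. Every original cycle contained some $R_j$, so this is a Hamilton cycle. ∎

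## 6 Blocks

Let $F$ be thin. A *block* is a path $Q$ contained in $F$, together with a non-empty set $A(Q)$ of its vertices. The set $A(Q)$ must avoid the first two and the last two vertices of $Q$. The *buffers* of $Q$ are its maximal initial segment and its maximal final segment avoiding $A(Q)$.

For a family $\mathcal Q$ of blocks write $A(\mathcal Q)=\bigcup_{Q\in\mathcal Q}A(Q)$. We call $\mathcal Q$ a *block system* if

- **B1** its blocks are vertex-disjoint;
- **B2** $|A(Q)|\le n/t^2$ for all $Q\in\mathcal Q$;
- **B3** $|A(\mathcal Q)|\ge n/20$.

Given $\Pi\subseteq V$, an *obstacle* for $F$ and $\Pi$ is a non-empty set $S$ such that
$$|S|<2m,\qquad|N(S)\cap\Pi|\le6|S|,$$
and each vertex of $S$ has degree at most one in $F$ or lies in $N_F[\Pi]$.

**Lemma 8.** *Let $F$ be a thin graph with fewer than $n$ edges, let $\mathcal Q$ be a block system in $F$, and let $\Pi\subseteq V$. Using $O(n^4)$ searches we can find either an obstacle for $F$ and $\Pi$, or a thin graph $F'$ with $|E(F)|+1$ edges such that*

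(i) *at most $6t$ edges of $F$ are missing from $F'$, and each of them has an end in $\Pi\cup A(\mathcal Q)$;*

(ii) *each cycle of $F'$ is a cycle of $F$, or contains a buffer all of whose vertices have degree two in $F$.*

*Proof.* By **B2** and **B3** we can split $\mathcal Q$ greedily into four families $\mathcal Q_1,\dots,\mathcal Q_4$ such that each set $A_i=A(\mathcal Q_i)$ has at least $n/90$ vertices.

Since $F$ has fewer than $n$ edges, there are vertices $x,y$, possibly equal, with $\deg_F+\mathbf 1_x+\mathbf 1_y\le2$. By (1), this function does not change when one of $x,y$ is used as an origin and is then replaced by the final tip. So we may rotate alternately from the two vertices.

**The procedure.** It has three stages.

*Stage 1.* Run $\mathrm{SEARCH}(F,x,\Pi)$. For each stored state $(F_1,x_1)$ run $\mathrm{SEARCH}(F_1,y,\Pi)$, and denote its stored states by $(F_2,y_1)$.

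If one of these searches is not wide, we stop. By Lemma 2(ii) and Lemma 1(ii), it gives an obstacle for $F$ and $\Pi$ or an extension. An extension satisfies (i) and (ii). From now on assume that all these searches are wide.

*Stage 2.* For each outcome $(F_2,x_1,y_1)$ of Stage 1, run $\mathrm{SEARCH}(F_2,x_1,A_1)$. For each stored state $(F_3,x_2)$ run $\mathrm{SEARCH}(F_3,y_1,A_2)$, and denote its stored states by $(F_4,y_2)$.

*Stage 3.* Consider each outcome $(F_4,x_2,y_2)$ of Stage 2. Call a block *intact* if none of its vertices was touched by the two sequences of Stage 1 which led to this outcome. For $i=3,4$, let $J_i$ be the spanning graph whose edges are those of the intact blocks of $\mathcal Q_i$. Let $A'_i$ be the union of the sets $A(Q)$ over these blocks. Run
$$\mathrm{SEARCH}(J_3,x_2,A'_3)\quad\text{and}\quad\mathrm{SEARCH}(J_4,y_2,A'_4).$$
If they store states $(J'_3,x_3)$ and $(J'_4,y_3)$ with $x_3\ne x_2$, $y_3\ne y_2$ and $x_3y_3\in E(G)$, return
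$$F'=(F_4-J_3-J_4)+J'_3+J'_4+x_3y_3.\tag{4}$$

Stage 3 is well defined because of the following observation.

> $(*)$ Let $v$ lie in a block of $\mathcal Q_j$ and be untouched in Stage 1. Then $v$ stays untouched in Stage 2 as long as no pivot from $A_j$ is used.

Indeed, $v$ is different from $x_1$ and $y_1$, and it has the same neighbours in $F_2$ as in $F$. Both neighbours in $F$ of a vertex of $A(Q)$ lie in $Q$. Hence $v\notin N_{F_2}[A_i]$ for $i\ne j$, and $(*)$ follows from Lemma 1(ii).

In particular, the vertices of the intact blocks of $\mathcal Q_3\cup\mathcal Q_4$ have the same edges in $F_4$ as in $F$, and none of them is $x$, $y$, $x_2$ or $y_2$. Thus $x_2$ and $y_2$ are isolated in $J_3$ and $J_4$.

**The procedure returns a graph.** Let $D$ be given by Lemma 4 for $F,A_1,A_2$. A wide search stores a tip outside $D$. In Stage 1 choose $x_1\notin D$ of minimum depth, and then $y_1\notin D$ of minimum depth. All other tips of these two sequences lie in $D$. By Lemma 1(i), the touched vertices outside $N_F[D]$ belong to $N_F[\{x_1,y_1\}]$, so there are at most six of them.

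This choice determines the intact blocks. At most $4t+2$ vertices were touched, so
$$|A'_3|,\ |A'_4|\ge\frac n{90}-(4t+2)\frac n{t^2}\ge\frac n{100}.$$
Let $D'$ be given by Lemma 4 for $F,A'_3,A'_4$.

By the choice of $D$, $\mathrm{SEARCH}(F_2,x_1,A_1)$ is wide. Choose in it a state $(F_3,x_2)$ with $x_2\notin D'$. By $(*)$, still at most six vertices of $A_2\setminus N_F[D]$ have been touched. So $\mathrm{SEARCH}(F_3,y_1,A_2)$ is wide as well, and we choose in it a state $(F_4,y_2)$ with $y_2\notin D'$.

The vertices of $A'_i$ have the same edges in $J_i$ as in $F$. By the choice of $D'$, both searches of Stage 3 are wide. By Lemma 1(ii), their tips other than the origins lie in blocks of $\mathcal Q_3$ and of $\mathcal Q_4$, respectively. These tips form two disjoint sets of at least $m$ vertices, and **P2** gives the required edge $x_3y_3$.

**Any returned graph has the stated properties.** By Lemma 1(ii), every vertex touched in Stage 3, other than $x_2$ and $y_2$, is an inner vertex of an intact block of the corresponding family. Such a vertex has no edges in $F_4-J_3-J_4$. Hence the four edge sets in (4) are disjoint. By (1),
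$$\deg_{F'}=\deg_{F_4}+\mathbf 1_{x_2}+\mathbf 1_{y_2}=\deg_F+\mathbf 1_x+\mathbf 1_y.\tag{5}$$
So $F'$ is thin and has $|E(F)|+1$ edges. It arises from six sequences of at most $t$ rotations, which gives (i).

To prove (ii), follow the sequence from $(J_3,x_2)$ to $(J'_3,x_3)$. All graphs in it are linear forests, and each pivot has degree two when it is used. We claim that after every rotation the tip and $x_2$ lie on different paths. This is clear after the first rotation, since $x_2$ was isolated. For a later rotation there are two possibilities.

- The pivot lies on the path of the tip. Then this path keeps its vertex set, and the new tip lies on it.
- The pivot $u$ lies on another path. Then the path of the new tip is the part cut off by deleting $uu'$. This part avoids $x_2$, because $u'$ was chosen farthest from the origin $x_2$.

This proves the claim.

By (1), the vertices of degree one in $J'_3$ are $x_2$, $x_3$ and the ends of the intact blocks of $\mathcal Q_3$. By the claim, every component of $J'_3$ with at least one edge contains an end of such a block. It then contains the whole buffer at that end, since no edge of a buffer is incident to a pivot. The same holds for $J'_4$.

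Now take a cycle of $F'$. If it is a cycle of $F_4$, then it is a cycle of $F$, because rotations create no cycles. Otherwise it contains an edge of $J'_3$, an edge of $J'_4$, or the edge $x_3y_3$. In each case it meets a component of $J'_3$ or $J'_4$ with at least one edge. The cycle is a component of $F'$, so it contains this whole path, and hence a buffer of an intact block. This buffer avoids $x$ and $y$. By (5), its vertices have degree two in $F$. ∎

## 7 Correctness of RHAM

We now specify the algorithm and prove Theorem 1. Let $|U|=\lceil n/2\rceil$ and $W=V\setminus U$. A *round* is one pass through the steps of RHAM. At the beginning of each round we have sets $B\subseteq Z\subseteq V$ and a linear forest $F_0$ such that

- **I1** all vertices of $B$ have degree two in $F_0$;
- **I2** $Z$ contains $N(B)\cap U$ and all vertices which are not isolated in $F_0$;
- **I3** $|B|<m$ and $|Z|\le9|B|$.

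These conditions hold before the first round. In each round we put $\Pi=U\setminus Z$. No pivot in Steps 2 and 3 will lie in $Z$, so these steps never delete an edge of $F_0$. Whenever an obstacle appears, we go to Step 4.

**Step 1.** By **I3** we have $|W\setminus Z|\ge0.49n$. Lemma 7 gives a frame $H$ in $W\setminus Z$.

**Step 2.** Start with $F=F_0\cup H$. As long as possible, add an edge of $G$ which joins ends of two different paths of $F$. When this stops, choosing one end of each path gives an independent set. By **P2** there are fewer than $2m$ paths.

Put $g=\lfloor n/(10t^2)\rfloor$. We maintain the following conditions: $F$ contains $F_0\cup H$, it has fewer than $2m$ paths, and each of its cycles other than $H$ has at least $g$ vertices.

Suppose that $F$ is not yet a 2-factor. Let $Y$ be the set of vertices outside $Z$ which lie on cycles other than $H$.

*Case 1: $|Y|\ge m$.* Take $x$ of degree at most one and run $\mathrm{SEARCH}(F,x,\Pi)$. If it is not wide, Lemmas 1 and 2 give an obstacle or an extension. In the latter case we replace $F$ by the extension.

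If the search is wide, we destroy a cycle. If some tip $z$ lies in $Y$, then the cycle of $F$ through $z$ is absent from $F_z$. Otherwise **P2** gives an edge $zu$, where $z$ is a tip and $u\in Y$. The cycle of $F$ through $u$ is either absent from $F_z$ or is destroyed by rotating $(F_z,z)$ with pivot $u$. In each case we replace $F$ by the resulting graph. It has the same number of edges and fewer cycles, none of them new.

*Case 2: $|Y|<m$.* Cut each path of $F$ into consecutive segments of $10g$ vertices, where the last segment may be shorter. There are at most $n/(10g)$ cuts. For a segment $Q$, let $A(Q)$ consist of its vertices except for

- the vertices of $Z$;
- the $g$ vertices on either side of each cut;
- the first two and the last two vertices of each path of $F$.

The segments with $A(Q)\ne\emptyset$ are blocks satisfying **B1** and **B2**. They also satisfy **B3**, because
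$$|A(\mathcal Q)|\ge n-|V(H)|-|Y|-|Z|-\frac n5-8m\ge0.3n-18m.$$
Each buffer contains an end of a path of $F$ or has at least $g$ vertices.

Apply Lemma 8. Unless it gives an obstacle, replace $F$ by $F'$. By Lemma 8(ii), all new cycles have at least $g$ vertices.

In both cases all pivots lie outside $Z\cup V(H)$, so our conditions are preserved. Each change adds an edge, or keeps the number of edges and lowers the number of cycles. Hence, unless an obstacle appears, we reach a 2-factor which contains $F_0\cup H$ and has at most $n/g\le11t^2$ cycles other than $H$.

**Step 3.** From each cycle other than $H$ delete one edge which is not in $F_0$. Such an edge exists, since $F_0$ has no cycles. The resulting graph $F$ has at least $n-11t^2$ edges, and $H$ is its only cycle.

For $1\le i\le s$, let $Q_i$ be the subpath of $H$ which starts with $R_{2i-1}$, passes through $L_i$ and ends with $R_{2i}$. Put $A(Q_i)=V(L_i)$. These are disjoint blocks, and each of their buffers contains one of the paths $R_j$.

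Apply Lemma 8 repeatedly, each time with those blocks $Q_i$ which are still contained in the current graph. At most $11t^2$ applications are needed. By Lemma 8(i), they destroy at most $66t^3$ blocks in total. Since
$$\ell\le \frac n{t^2}\qquad\text{and}\qquad(s-66t^3)\ell\ge\frac n{20},$$
the remaining blocks always form a block system.

By Lemma 8(i), no edge of a path $R_j$ is deleted. By Lemma 8(ii), every cycle always contains some $R_j$. So, unless an obstacle appears, we reach an anchored 2-factor. Lemma 7 turns it into a Hamilton cycle.

**Step 4.** Let $S$ be an obstacle for the current graph $F\supseteq F_0$ and $\Pi$. A vertex of $B$ has degree two in $F$. By **I1** and **I2**, it lies in $Z$ together with both its neighbours in $F$, so it is not in $N_F[\Pi]$. Therefore $S\cap B=\emptyset$. Put
$$B'=B\cup S,\qquad Z'=Z\cup S\cup(N(S)\cap U).$$
Then $|Z'|\le9|B|+7|S|\le23m$. The set $U\setminus Z'$ has at least $m$ vertices, is disjoint from $B'$, and contains no neighbour of $B'$. By **P2** we get $|B'|<m$.

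Apply Lemma 3 to $F_0$, $B$ and $S$. Add to $Z'$ all vertices which are not isolated in the new forest. At most $2|S|$ of them are new, so now $|Z'|\le9|B'|$. The sets $B'$, $Z'$ and the new forest satisfy **I1**–**I3**, and we begin the next round with them.

Every unsuccessful round enlarges $B$, and always $|B|<m$. Hence one of the first $m$ rounds ends with a Hamilton cycle. Together with Appendix A, this proves Theorem 1. ∎

## Appendix A

We bound the running time. A search stores at most $n$ states and needs to try at most $n$ pivots from each of them, once. A rotation takes time $O(n)$, so a search takes time $O(n^3)$. This holds also without the depth limit. Thus Lemma 3 takes time $O(n^4)$ and Lemma 8 takes time $O(n^7)$.

A step in Lemma 6 uses $O(k)$ breadth-first searches or augmenting paths, and at most one call of the rule from Lemma 7. It takes time $O(kn^2)$. A frame is therefore built in time $O(k^2n^3)=O(n^4)$.

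A round uses Lemma 8 $O(n)$ times, and Case 1 of Step 2 occurs $O(n^2)$ times. So a round takes time $O(n^8)$. There are at most $m$ rounds, and RHAM takes time $O(n^9)$.

## Appendix B

*Proof of Theorem 2.* We check that $G_\tau$ has **P1** and **P2** with high probability. The argument is standard (compare Bollobás (1984)), and we include it for completeness.

Give the pairs of vertices independent labels, uniform in $[0,1]$, and let $G_p$ consist of the pairs with labels at most $p$. This couples the random graph process with all the graphs $G(n,p)$. By Erdős and Rényi (1961), for $p=(\ln n+\ln\ln n+c_n)/n$ the probability that $G_p$ has minimum degree at least two has the limit displayed in Theorem 2. This event is the same as $G_p\supseteq G_\tau$, and it is necessary for $G_p$ to be Hamiltonian. So it suffices to prove the first assertion of the theorem.

Put $p_0=\ln n/n$ and $p_1=2p_0$. By the same result, with high probability $G_{p_0}\subseteq G_\tau\subseteq G_{p_1}$.

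**P2** The probability that this property fails in $G_{p_0}$ is at most $4^n(1-p_0)^{m^2}=o(1)$.

**P1** Call a vertex *small* if its degree in $G_{p_0}$ is less than $30$, and *large* otherwise. Fix a path of length $j\le4$ in the complete graph. The probability that both its ends have fewer than $30$ neighbours off the path in $G_{p_0}$ is $n^{-2+o(1)}$, independently of the labels on the path. Thus the probability that two small vertices are within distance four in $G_{p_1}$ is at most
$$\sum_{j=1}^4n^{j+1}p_1^j\,n^{-2+o(1)}=o(1).$$

Next we show that, with high probability, every set $A$ of $a<m$ large vertices has $|N(A)|\ge6a$ in $G_{p_0}$. Suppose that this fails for some $a\le n/(7\ln^3n)$. Then $A\cup N(A)$ has $r<7a$ vertices and spans at least $15a\ge2r$ edges. The probability that such a set exists is at most
$$\sum_{r\le n/\ln^3n}\binom nr\binom{\binom r2}{2r}p_0^{2r}\le\sum_{r\le n/\ln^3n}\left(\frac{e^3r\ln^2n}{16n}\right)^r=o(1).$$
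For $n/(7\ln^3n)\le a<m$ the probability of failure is at most
$$\sum_a\binom na\binom n{6a}(1-p_0)^{a(n-7a)}\le\sum_a\exp\left(O(a\ln\ln n)-\tfrac12a\ln n\right)=o(1).$$

Assume that all these events hold, and consider $G_\tau$. Choose two neighbours of each small vertex, and let $\Lambda$ consist of the small vertices and the chosen ones. As small vertices are at distance at least five from each other, the chosen vertices are distinct and large, and every vertex has at most three neighbours in $\Lambda$.

Let $|X|<m$, and let $X_s$ and $X_l$ be the sets of small and of large vertices of $X$. At least $2|X_s|-|X_l|$ vertices of $N(X)$ lie in $\Lambda$. At least $|N(X_l)|-3|X_l|\ge3|X_l|$ vertices of $N(X)$ lie outside $\Lambda$. Hence $|N(X)|\ge2|X|$.

Both properties pass to all supergraphs of $G_\tau$, and Theorem 1 completes the proof. ∎
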